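\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\wt}{\widetilde}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\title[Nef classes on Calabi-Yau manifolds]{Nef classes on Calabi-Yau manifolds and limits of Kähler forms for families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every nef $(1,1)$-class on a Calabi-Yau manifold, rational or not, is shown to contain a closed positive current with vanishing Lelong numbers. The proof uses Green's functions of twisted Kähler-Einstein metrics whose volumes may tend to zero, and it covers nef adjoint classes of klt type on any compact Kähler manifold. For compact families of Calabi-Yau manifolds, the fiberwise Ricci flat Kähler forms on the total space acquire no Lelong numbers when the polarization moves along a line to a nef class.
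\end{abstract}

\maketitle

\section{Introduction}
By Yau's theorem \cite{yau} each Kähler class on a Calabi-Yau manifold has a distinguished positive representative, the Ricci flat form. For a polarized family, Braun, Choi and Schumacher \cite{bcs} assembled these forms into a Kähler form on the total space, provided that the Green's functions of the fibers have a common lower bound. We ask how much of this positivity survives on the boundary of the Kähler cone, that is, for nef classes. There the volume may tend to zero, and the limits of the Ricci flat forms are only currents.

On a general Kähler manifold very little survives: the only positive current in a nef class can be the current of integration over a divisor \cite[Example 1.7]{dps94}. For Calabi-Yau manifolds, Tosatti conjectured that every nef class contains a positive current with bounded potentials. He also pointed out that it is an open problem to find one with vanishing Lelong numbers \cite[Section 4.1]{t23}. We solve the latter problem in all dimensions.

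\medskip
\noindent\textit{A real $(1,1)$-class on a Calabi-Yau manifold is nef if and only if it contains a closed positive current all of whose Lelong numbers vanish.}
\medskip

Here a Calabi-Yau manifold is a compact Kähler manifold with $c_{1,\R}=0$. The class need not be rational or big, and the manifold need not be projective. The ``if'' part follows from Demailly's regularization theorem \cite{dem}. The other part is a special case of the theorem below. We call a closed positive $(1,1)$-current \emph{klt} if locally it equals $\ddb\rho$ with $e^{-\rho}$ integrable.

\begin{theorem}\label{th1}
Let $\lambda\in H^{1,1}(X,\R)$ be a nef class on a compact Kähler manifold $X$. Assume that for some real number $m\geq0$ the class $m\lambda+2\pi c_1(X)$ contains a klt current. Then $\lambda$ contains a closed positive current with vanishing Lelong numbers.
\end{theorem}

For instance, let $\Delta$ be an effective real divisor such that $(X,\Delta)$ is klt, and let $\beta$ be the class of a smooth semi-positive form. The assumption holds
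\begin{itemize}
\item[(a)] for every nef class $\lambda$, if $2\pi c_1(K_X+\Delta)+\beta=0$ (take $m=0$);
\item[(b)] for $\lambda=2\pi c_1(K_X+\Delta)+\beta$, whenever this class is nef (take $m=1$).
\end{itemize}

Theorem~\ref{th1} allows us to follow the construction of \cite{bcs} to the boundary of the Kähler cone.

\begin{theorem}\label{th2}
Let $f:\cX\to S$ be a holomorphic family of Calabi-Yau manifolds, where $(\cX,\omega)$ and $(S,\omega_S)$ are compact Kähler manifolds, and let $\lambda$ be a nef class on $\cX$. For $0<t\leq1$ let $\omega_{\cX,t}$ be the normalized form \eqref{eq:norm}, whose restrictions to the fibers are the Ricci flat forms for the polarization $\lambda+t[\omega]$. Then for every sufficiently large $c$, independent of $t$, the following holds.
\begin{itemize}
\item[(a)] The forms $\wt\omega_t=\omega_{\cX,t}+c\,f^*\omega_S$ are Kähler, and their classes are bounded.
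\item[(b)] Every weak limit of $\wt\omega_t$ for $t\to0$ has vanishing Lelong numbers.
\end{itemize}
\end{theorem}

For an effective family one may take the Weil-Petersson form as $\omega_S$. If $S$ is a point, the theorem says that all weak limits of the Ricci flat forms in the classes $\lambda+t[\omega]$ have vanishing Lelong numbers. The regularity of these limits is one of the questions in \cite[Section 1.3]{t25}. We do not prove that the potentials are bounded or that the weak limit is unique.

The earlier results concern special classes. For nef and big classes the vanishing of Lelong numbers is due to Boucksom \cite{bou}. On K3 surfaces, Filip and Tosatti found nef classes without smooth semi-positive representatives \cite{ft18}, and they obtained continuous potentials for irrational Néron-Severi classes under additional assumptions \cite{ft23}. Verbitsky \cite{ver} studied Lelong sets of isotropic nef classes on hyperkähler manifolds. The uniqueness of the positive current in such classes is treated in \cite{ssv,fo}. Closest to Theorem~\ref{th1} are two recent preprints: \cite{oa1} gives vanishing Lelong numbers for nef rational adjoint divisors of projective klt pairs, which may be singular, and \cite{oa2} gives numerical semiampleness of nef rational adjoint classes on compact Kähler manifolds. Both statements are restricted to rational classes, and neither is used here. By \cite{ft18}, semiampleness fails for real classes.

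Our method has the following sources. Lower Ricci bounds are produced by twisted Monge-Ampère equations as in \cite{dps93}, and Green's functions are used along a continuity path as in \cite{bm}. The comparison of degenerating potentials with envelopes appears in \cite{fgs}. The main step, Proposition~\ref{pr:main}, is an estimate in the spirit of Skoda \cite{sk} and Demailly-Kollár \cite{dk}. Their constants depend on the background metric, whereas our background metrics collapse.

\section{Nef classes on Kähler manifolds}\label{se:nef}
Let $(X,\omega)$ be a compact, connected Kähler manifold of dimension $n$. For a Kähler form $\sigma$ we write
$$
\mu_\sigma=\frac{\sigma^n}{\int_X\sigma^n},\qquad \Ric(\sigma)=-\ddb\log\sigma^n,\qquad \Box_\sigma u=-\tr_\sigma(\ddb u),
$$
and we set $\mu=\mu_\omega$. We collect the facts from pluripotential theory that will be used.

Let $\theta$ be a smooth closed real $(1,1)$-form. A quasi-plurisubharmonic function $\psi$ is \emph{$\theta$-psh} if $\theta+\ddb\psi\geq0$. Such functions lie in $L^r$ for all $r<\infty$. If $\theta\leq A\omega$, then
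\begin{equation}\label{eq:hartogs}
\sup_X\psi\leq\int_X\psi\,d\mu+C(X,\omega,A),
\end{equation}
and those with mean value zero form a relatively compact subset of $L^1$.

By \cite{sk}, $e^{-k\psi}$ is integrable for small $k>0$. It is integrable for all $k>0$ if and only if all \emph{Lelong numbers} of $\psi$ vanish. By the \emph{openness theorem} \cite{ber}, $e^{-\psi}\in L^1$ implies $e^{-\psi}\in L^r$ for some $r>1$.

We need two kinds of \emph{regularization}. If $[\theta]$ is a Kähler class, every $\theta$-psh function is a decreasing limit of smooth $\theta$-psh functions \cite{bk}. For arbitrary $\theta$, it is a decreasing limit of smooth functions $\psi_j$ with
\begin{equation}\label{eq:dem}
\theta+\ddb\psi_j\geq-\ell_j\,\omega,
\end{equation}
where the functions $\ell_j\geq0$ are continuous, uniformly bounded, and tend to zero at each point where the Lelong number of $\psi$ vanishes \cite[Theorem 1.1]{dem}. In particular $\ell_j\to0$ almost everywhere.

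The class $\lambda=[\theta]$ is \emph{nef} if $\theta_t=\theta+t\omega$ represents a Kähler class for all $t>0$. In this case the \emph{envelopes}
$$
V_t=\sup\{\psi\leq0:\ \psi\text{ is $\theta_t$-psh}\},\qquad t\geq0,
$$
are $\theta_t$-psh. As $t$ decreases to $0$, they decrease to a non-positive $\theta$-psh function that is at least $V_0$, hence equal to $V_0$. By dominated convergence
\begin{equation}\label{eq:env}
V_t\to V_0\quad\text{in }L^r(\mu)\text{ for all }r<\infty.
\end{equation}

\section{Twisted Kähler-Einstein metrics}
Throughout this section $p=2n+2$ and $q=1+\frac1{2n}$. No lower bound for volumes is assumed.

\begin{definition}
Let $a>0$, and let ${\rm ric}_\sigma$ be the smallest eigenvalue of $\Ric(\sigma)$ with respect to $\sigma$. We set
$$
\kappa_a(\sigma)=\int_X\max(0,-{\rm ric}_\sigma-a)^{n+1}\,d\mu_\sigma .
$$
We say that $\sigma$ has isoperimetric constant $\gamma>0$ if all smooth domains $U\subset X$ satisfy
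$$
\frac{{\rm area}(\partial U)}{\vol(X)}\geq\gamma\,\min\bigl(\mu_\sigma(U),1-\mu_\sigma(U)\bigr)^{1-1/p}.
$$
\end{definition}

We quote two theorems.

\begin{proposition}\label{pr:known}
\begin{itemize}
\item[(a)] {\rm(\cite[Theorem 3]{gal})} Given $a,D>0$ there are numbers $\varepsilon_0(D)>0$ and $\gamma(D)>0$, depending only on $n,a,D$, such that every $\sigma$ with $\diam(\sigma)\leq D$ and $\kappa_a(\sigma)\leq\varepsilon_0(D)$ has isoperimetric constant $\gamma(D)$.
\item[(b)] {\rm(\cite{gpss})} Given $A>0$ and $r>1$ there is $D_0=D_0(X,\omega,A,r)$ such that $\diam(\sigma)\leq D_0$ whenever $\int_X\sigma\wedge\omega^{n-1}\leq A$ and $\|d\mu_\sigma/d\mu\|_{L^r(\mu)}\leq A$.
\end{itemize}
\end{proposition}

\subsection{Green's functions}
Denote by $\overline u$ the mean value of $u$ with respect to $\mu_\sigma$. The Green's function is normalized by
$$
u(x)-\overline u=\int_XG_\sigma(x,y)\,\Box_\sigma u(y)\,d\mu_\sigma(y),\qquad\int_XG_\sigma(x,y)\,d\mu_\sigma(y)=0.
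$$
The following consequences of the isoperimetric inequality are standard.

\begin{lemma}\label{le:green}
Let $\sigma$ have isoperimetric constant $\gamma$. There are $b,C>0$, depending only on $n$ and $\gamma$, such that all unit balls have $\mu_\sigma$-measure at least $b$, such that $G_\sigma\geq-C$, and such that for all smooth $u$
\begin{eqnarray}
u-\overline u&\leq&C\sup_X\Box_\sigma u,\label{eq:mean}\\
\|u-\overline u\|_{L^q(\mu_\sigma)}&\leq&C\,\|\Box_\sigma u\|_{L^1(\mu_\sigma)}.\label{eq:Lq}
\end{eqnarray}
\end{lemma}
\begin{proof}
The measure $M(R)$ of a ball of radius $R$ satisfies $M'\geq\gamma M^{1-1/p}$ as long as $M\leq1/2$. This gives $b=\min(1/2,(\gamma/p)^p)$.

The isoperimetric inequality implies the Sobolev inequality $\|u-\overline u\|_{2p/(p-2)}\leq C\|\nabla u\|_2$. By the argument of Cheng and Li \cite{cl}, the heat kernel with respect to $\mu_\sigma$ then satisfies $|H_t-1|\leq Ct^{-p/2}$ for all $t>0$. Since $H_t\geq0$ and $G_\sigma=\int_0^\infty(H_t-1)\,dt$, we get $G_\sigma\geq-C$. Integration of $\Box_\sigma u$ against $G_\sigma+C\geq0$ gives \eqref{eq:mean}.

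Interpolation with $\|H_t(x,\cdot)-1\|_1\leq2$ yields $\|H_t(x,\cdot)-1\|_q\leq Ct^{-(n+1)/(2n+1)}$. We use this for $t\leq1$ and the uniform bound for $t\geq1$, and obtain $\|G_\sigma(x,\cdot)\|_q\leq C$. Now \eqref{eq:Lq} follows from the symmetry of $G_\sigma$ and Minkowski's inequality.
\end{proof}

\subsection{Volume forms and diameters}
For cohomologous Kähler forms, closeness of the volume forms in $L^1$ controls the diameter. It is essential that the bound in the next lemma does not depend on $b$.

\begin{lemma}\label{le:diam}
Given $b>0$ there is $\delta_0=\delta_0(n,b)>0$ with the following property. Let $\omega_0,\omega_1$ be cohomologous Kähler forms with measures $\mu_0$ and $\mu_1=J\mu_0$. Assume that $\omega_0$ has isoperimetric constant $\gamma_0$, that all unit balls of $\omega_1$ have $\mu_1$-measure at least $b$, and that $\int_X|J-1|\,d\mu_0\leq\delta_0$. Then
$$
\diam(\omega_1)\leq4p/\gamma_0+2.
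$$
\end{lemma}
\begin{proof}
We choose $\delta_0$ so that $\delta_1=\delta_0+\sqrt{n\delta_0}$ satisfies $\delta_0+\delta_1<b$.

Let $e_1\geq\dots\geq e_n$ be the eigenvalues of $\omega_1$ with respect to $\omega_0$. Their product is $J$, and $\int_X\sum e_i\,d\mu_0=n$ because the forms are cohomologous. Replace both $e_1$ and $e_n$ by $\sqrt{e_1e_n}$ and apply the inequality of arithmetic and geometric means. This shows
$$
(\sqrt{e_1}-\sqrt{e_n})^2\leq\sum e_i-nJ^{1/n}\leq\sum e_i-n+n|J-1|,
$$
and the integral of the right-hand side is at most $n\delta_0$. Moreover $\sqrt{e_n}\leq J^{1/2n}\leq1+|J-1|$. Hence
\begin{equation}\label{eq:e1}
\sqrt{e_1}\leq1+g\quad\text{for a function }g\geq0\text{ with }\int_Xg\,d\mu_0\leq\delta_1.
\end{equation}

Let $h$ be $1$-Lipschitz with respect to $\omega_1$, and let $0$ be a median of $h$ with respect to $\mu_0$. Then $|\nabla h|_{\omega_0}\leq\sqrt{e_1}$. For $\xi\geq0$ set
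$$
M(\xi)=\mu_0(h>\xi)\leq\tfrac12,\qquad y(\xi)=\int_\xi^\infty M(\xi')^{1-1/p}\,d\xi'.
$$
The coarea formula, the isoperimetric inequality and \eqref{eq:e1} give
$$
\gamma_0\,y(\xi)\leq\int_{\{h>\xi\}}|\nabla h|_{\omega_0}\,d\mu_0\leq M(\xi)+\delta_1.
$$
On the interval $I=\{\xi\geq0:M(\xi)\geq\delta_1\}$ we have $\gamma_0y\leq2M$, and therefore $-y'\geq(\gamma_0y/2)^{1-1/p}$ almost everywhere. If $I$ is not empty, then $y(0)\leq1/\gamma_0$. Integrating the resulting inequality for $(y^{1/p})'$, we see that $I$ has length at most $R=2p/\gamma_0$.

Thus $\mu_0(h>R)\leq\delta_1$ and $\mu_1(h>R)\leq\delta_0+\delta_1<b$. The set $\{h>R\}$ cannot contain a unit ball of $\omega_1$, so $h\leq R+1$. The same holds for $-h$. We apply this to the distance functions of $\omega_1$, with a median subtracted.
\end{proof}

\subsection{The estimate along the continuity path}
Let $\omega_0$ be a Kähler form, $\phi$ a smooth function, and $a>0$. By \cite{aub,yau}, for $0\leq\tau\leq1$ there is a unique Kähler potential $v_\tau$ with
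\begin{equation}\label{eq:path}
\omega_\tau^n=e^{av_\tau-\tau\phi}\,\omega_0^n,\qquad\omega_\tau=\omega_0+\ddb v_\tau .
\end{equation}
It depends smoothly on $\tau$, and $v_0=0$. We write $\mu_\tau=\mu_{\omega_\tau}=e^{F_\tau}\mu_0$ with $F_\tau=av_\tau-\tau\phi$, and
$$
\delta(\tau)=\int_X|e^{F_\tau}-1|\,d\mu_0,\qquad\cE(\tau)=\int_XF_\tau\,(e^{F_\tau}-1)\,d\mu_0.
$$

\begin{lemma}\label{le:ent}
For all $K\geq1$
\begin{gather}
\delta(\tau)^2\leq\cE(\tau)\leq\int_X|\phi|\,d\mu_0+\int_X|\phi|\,d\mu_\tau,\label{eq:ent}\\
\mu_\tau(F_\tau>K)\leq2\,\cE(\tau)/K.\label{eq:tail}
\end{gather}
\end{lemma}
\begin{proof}
Integration by parts gives
$$
\int_Xv_\tau(\omega_0^n-\omega_\tau^n)=\sum_{i=0}^{n-1}\int_X\sqrt{-1}\,\partial v_\tau\wedge\overline\partial v_\tau\wedge\omega_0^i\wedge\omega_\tau^{n-1-i}\geq0.
$$
So $\cE(\tau)=\int_X(av_\tau-\tau\phi)(d\mu_\tau-d\mu_0)\leq\tau\int_X\phi\,(d\mu_0-d\mu_\tau)$, which proves the upper bound in \eqref{eq:ent}. The lower bound follows from $(e^x-1)^2\leq x(e^x-1)(e^x+1)/2$ and the Cauchy-Schwarz inequality. Finally $x(e^x-1)$ is non-negative, and it is at least $Ke^x/2$ for $x>K$. This gives \eqref{eq:tail}.
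\end{proof}

\begin{proposition}\label{pr:main}
Given $a,D_0>0$ there are $\varepsilon,C>0$, depending only on $n,a,D_0$, such that the conditions
\begin{itemize}
\item[(i)] $\diam(\omega_0)\leq D_0$,
\item[(ii)] $\kappa_a(\omega_\tau)\leq\varepsilon$ for all $\tau\in[0,1]$,
\item[(iii)] $\ddb\phi=\chi_1-\chi_0$ with closed semi-positive forms $\chi_0,\chi_1$ in the class $k[\omega_0]$, where $0<k\leq a$,
\item[(iv)] $\int_X|\phi|\,d\mu_0\leq\varepsilon$
\end{itemize}
imply $\int_Xe^{-\phi}\,d\mu_0\leq C$.
\end{proposition}
\begin{proof}
Let $\gamma_0=\gamma(D_0)$, $D_1=\max(D_0,4p/\gamma_0+2)$ and $D=D_1+1$. We first require $\varepsilon\leq\min(\varepsilon_0(D_0),\varepsilon_0(D),e^{-2})$, so that $\omega_0$ has isoperimetric constant $\gamma_0$. We claim that for sufficiently small $\varepsilon$
\begin{equation}\label{eq:boot}
\diam(\omega_\tau)\leq D,\ \ \delta(\tau)\leq\tfrac12\qquad\Longrightarrow\qquad\diam(\omega_\tau)\leq D_1,\ \ \delta(\tau)\leq\tfrac14.
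\end{equation}

Assume the left-hand side. Then Lemma~\ref{le:green} applies to $\omega_\tau$ with $\gamma=\gamma(D)$, and its constants depend only on $n,a,D_0$. By (iii)
$$
\int_X|\Box_{\omega_\tau}\phi|\,d\mu_\tau\leq\int_X\tr_{\omega_\tau}(\chi_0+\chi_1)\,d\mu_\tau=2nk\leq2na.
$$
By \eqref{eq:Lq}, $\phi-\overline\phi$ is bounded in $L^q(\mu_\tau)$. The set $\{|\phi|\leq1\}$ has $\mu_0$-measure at least $3/4$ by (iv), hence $\mu_\tau$-measure at least $1/2$. So $|\overline\phi|\leq1+2\int_X|\phi-\overline\phi|\,d\mu_\tau$, and
\begin{equation}\label{eq:phiq}
\|\phi\|_{L^q(\mu_\tau)}\leq C_1=C_1(n,a,D_0).
\end{equation}
In particular $\cE(\tau)\leq C_1+1$ by \eqref{eq:ent}.

We now split $X$ according to whether $F_\tau\leq K$, where $K=\frac12\log(1/\varepsilon)\geq1$. By (iv), Hölder's inequality, \eqref{eq:phiq} and \eqref{eq:tail},
$$
\int_X|\phi|\,d\mu_\tau\leq e^K\varepsilon+C_1\,\mu_\tau(F_\tau>K)^{1-1/q}\leq\sqrt\varepsilon+C_1\Bigl(\frac{4(C_1+1)}{\log(1/\varepsilon)}\Bigr)^{1-1/q}.
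$$
The right-hand side tends to zero with $\varepsilon$. By \eqref{eq:ent} we can therefore fix $\varepsilon=\varepsilon(n,a,D_0)$ such that $\delta(\tau)\leq\min(1/4,\delta_0(n,b))$, with $b$ from Lemma~\ref{le:green}. Lemma~\ref{le:diam} gives $\diam(\omega_\tau)\leq D_1$, and \eqref{eq:boot} is proved.

The diameter and $\delta$ are continuous in $\tau$, and the right-hand side of \eqref{eq:boot} holds for $\tau=0$. Hence it holds for all $\tau$. So \eqref{eq:mean} and \eqref{eq:phiq} are available for $\tau=1$. Since $\Box_{\omega_1}(-v_1)=n-\tr_{\omega_1}\omega_0\leq n$, we get
$$
v_1\geq\int_Xv_1\,d\mu_1-nC=\frac1a\int_X(F_1+\phi)\,d\mu_1-nC\geq-\frac{C_1}a-nC,
$$
where $\int_XF_1\,d\mu_1\geq0$ by Jensen's inequality. The assertion now follows from $\int_Xe^{av_1-\phi}\,d\mu_0=1$.
\end{proof}

\section{Construction of the positive current}
We will show that the envelope $V_0$ has vanishing Lelong numbers. The idea is to apply Proposition~\ref{pr:main} to a multiple of $V_0-V_t$, which is small in $L^1$ by \eqref{eq:env}, with a twisted Kähler-Einstein metric in the class $\lambda+t[\omega]$ as background.

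\subsection{Nef adjoint classes}
Let $X$, $\lambda=[\theta]$ and $m$ be as in Theorem~\ref{th1}. By the assumption and the openness theorem, there are $r>1$ and a function $\rho\leq-1$ with
$$
m\theta+\Ric(\omega)+\ddb\rho\geq0,\qquad e^{-\rho}\in L^r(\mu).
$$
By \eqref{eq:dem} there are smooth functions $\rho\leq\rho_j\leq0$ with
\begin{equation}\label{eq:rhoj}
m\theta+\Ric(\omega)+\ddb\rho_j\geq-\ell_j\,\omega.
\end{equation}
For a Calabi-Yau manifold one takes $\omega$ Ricci flat, $m=0$, $\rho_j=\rho=-1$ and $\ell_j=0$.

Fix $k>0$ and set $a=k+m$. For $0<t\leq1$, an index $j$, and a smooth $\theta_t$-psh function $\psi\leq1$, let $u$ be the unique solution of
\begin{equation}\label{eq:ma}
\sigma=\theta_t+\ddb u>0,\qquad\mu_\sigma=e^{au-k\psi-\rho_j}\,\mu .
\end{equation}

\begin{lemma}\label{le:ma}
\begin{itemize}
\item[(a)] If $\psi\geq V_t$, then $\mu_\sigma\leq C_0\,e^{-\rho}\mu$, where $C_0$ is independent of $t$, $\psi$ and $j$.
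\item[(b)] Fix $t$ and $B>0$, and consider all $\psi$ with $|\psi|\leq B$. Then $|u|$ is bounded independently of $\psi$ and $j$. Moreover $\kappa_a(\sigma)\to0$ for $j\to\infty$, uniformly in $\psi$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\psi\leq1$ and $\rho_j\leq0$, we have $\int_Xe^{au}\,d\mu\leq e^k$. By Jensen's inequality and \eqref{eq:hartogs}, $u\leq C$ with $C>0$ independent of $t,\psi,j$. The definition of the envelope gives $u\leq V_t+C$. If $\psi\geq V_t$, then
$$
au-k\psi=k(u-\psi)+mu\leq aC,
$$
which proves (a).

In the proof of (b), constants $C'$ may depend on $t$ and $B$, but not on $\psi$ or $j$. We have $\mu_\sigma\leq C'e^{-\rho}\mu$, so the densities are bounded in $L^r$. Ko\l odziej's estimate \cite{kol} in the fixed Kähler class $[\theta_t]$ bounds the oscillation of $u$. Also $1\leq e^{a\sup u+kB}\int_Xe^{-\rho}\,d\mu$. Hence $|u|\leq C'$.

From \eqref{eq:ma} and \eqref{eq:rhoj} we obtain
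\begin{equation}\label{eq:ric}
\begin{split}
\Ric(\sigma)&=-a\sigma+k(\theta_t+\ddb\psi)+\bigl(m\theta_t+\Ric(\omega)+\ddb\rho_j\bigr)\\
&\geq-a\sigma-\ell_j\,\omega.
\end{split}
\end{equation}
Fix a Kähler form $\widehat\omega=\theta_t+\ddb\widehat u$. As the $\ell_j$ are uniformly bounded, the Chern-Lu inequality \cite{lu} reads
$$
-\Box_\sigma\log\tr_\sigma\widehat\omega\geq-a-C'\tr_\sigma\widehat\omega .
$$
Furthermore $-\Box_\sigma(u-\widehat u)=n-\tr_\sigma\widehat\omega$. The maximum principle, applied to $\log\tr_\sigma\widehat\omega-(C'+1)(u-\widehat u)$, shows that $\tr_\sigma\widehat\omega$ is bounded. So $\omega\leq C'\sigma$, and by \eqref{eq:ric}
$$
\kappa_a(\sigma)\leq C'\int_X\ell_j^{\,n+1}e^{-\rho}\,d\mu .
$$
This tends to zero by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
It is sufficient to show $\int_Xe^{-kV_0}\,d\mu<\infty$, since $k>0$ is arbitrary.

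By Lemma~\ref{le:ma}(a) and Proposition~\ref{pr:known}(b), all solutions of \eqref{eq:ma} with $\psi\geq V_t$ have diameter at most $D_0$, where $D_0$ is independent of $t,\psi,j$. Let $\varepsilon$ and $C$ be the constants of Proposition~\ref{pr:main} for $a$ and $D_0$. Let $r'$ be the exponent conjugate to $r$, and define $\varepsilon'>0$ by
$$
3k\,C_0\,\|e^{-\rho}\|_{L^r(\mu)}\,\varepsilon'=\varepsilon .
$$

By \eqref{eq:env} we can fix $t>0$ with $\|V_t-V_0\|_{L^{r'}(\mu)}\leq\varepsilon'$. As $[\theta_t]$ is a Kähler class, we can then fix a smooth $\theta_t$-psh function $\psi_0$ with
$$
V_t\leq\psi_0\leq1,\qquad\|\psi_0-V_t\|_{L^{r'}(\mu)}\leq\varepsilon'.
$$
The function $V_0$ is $\theta_t$-psh too, so it is the decreasing limit of a sequence of smooth $\theta_t$-psh functions. Let $\psi_1$ be any member of this sequence with $\psi_1\leq1$ and $\|\psi_1-V_0\|_{L^{r'}(\mu)}\leq\varepsilon'$. All but finitely many members qualify.

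Let $\omega_0=\theta_t+\ddb u_j$ solve \eqref{eq:ma} for $\psi_0$ and the index $j$, and set $\phi=k(\psi_1-\psi_0)$. We check the assumptions of Proposition~\ref{pr:main}. Condition (i) holds by the choice of $D_0$, and (iii) holds with $\chi_i=k(\theta_t+\ddb\psi_i)$. Condition (iv) follows from Lemma~\ref{le:ma}(a) and Hölder's inequality. The form $\omega_\tau$ of \eqref{eq:path} solves \eqref{eq:ma} for $\psi=(1-\tau)\psi_0+\tau\psi_1$, with potential $u_j+v_\tau$. By Lemma~\ref{le:ma}(b), condition (ii) holds once $j$ is large, depending on $\psi_1$. For such $j$
$$
\int_Xe^{au_j-k\psi_1-\rho_j}\,d\mu=\int_Xe^{-\phi}\,d\mu_0\leq C.
$$

The functions $u_j$ do not depend on $\psi_1$, and Lemma~\ref{le:ma}(b) gives $u_j\geq-C'$ for all $j$. Since $\rho_j\leq0$,
$$
\int_Xe^{-k\psi_1}\,d\mu\leq C\,e^{aC'}.
$$
This bound is independent of $\psi_1$. We let $\psi_1$ decrease to $V_0$ and use monotone convergence.
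\end{proof}

\subsection{Families of Calabi-Yau manifolds}
Let $f:\cX\to S$, $\omega$, $\omega_S$ and $\lambda=[\theta]$ be as in Theorem~\ref{th2}. Thus $f$ is a holomorphic submersion with connected fibers $\cX_s$. From now on $n=\dim\cX_s$ and $N=\dim\cX$. All Ricci flat Kähler forms on $\cX_s$ define the same probability measure $\mu_s$, which depends smoothly on $s$.

There is a unique smooth function $\varphi_t$ on $\cX$, with mean value zero on each fiber, such that $\omega_t'=\theta+t\omega+\ddb\varphi_t$ restricts to Ricci flat forms $\sigma_{t,s}$ on the fibers. With $\vol_t=\int_{\cX_s}\sigma_{t,s}^n$ we set
\begin{equation}\label{eq:norm}
\omega_{\cX,t}=\omega_t'-f^*\eta_t,\qquad\eta_t=\frac{f_*\bigl((\omega_t')^{n+1}\bigr)}{(n+1)\vol_t}.
\end{equation}
Then $f_*(\omega_{\cX,t}^{n+1})=0$, which is the normalization of \cite{bcs}. We need the following results from there, namely formula (1) and the estimate in the proof of the main theorem.

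\begin{proposition}[\cite{bcs}]\label{pr:bcs}
The curvature form of $K_{\cX/S}$ for the metric defined by the measures $\mu_s$ is $f^*\omega^{WP}$, where $\omega^{WP}\geq0$ is the Weil-Petersson form divided by the volume of the fibers. In particular $\omega^{WP}$ does not depend on $t$. If $G_{\sigma_{t,s}}\geq-C$ for all $s$, then $\omega_{\cX,t}+Cf^*\omega^{WP}\geq0$.
\end{proposition}

For a single manifold the next bound is known, see \cite{t09}.

\begin{lemma}\label{le:fib}
The diameters of $(\cX_s,\sigma_{t,s})$ are bounded independently of $s$ and $t$. Consequently Lemma~\ref{le:green} holds on the fibers with uniform constants.
\end{lemma}
\begin{proof}
Let $D$ be the diameter, realized by points $x_0,x_1$, and let $h$ be the distance from $x_0$. By the Bishop-Gromov inequality the balls of radius $D/4$ around $x_0$ and $x_1$ have measure at least $4^{-2n}$. So the variance of $h$ with respect to $\mu_s$ is at least $4^{-2n}(D/4)^2$. On the other hand
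$$
\int_{\cX_s}|\nabla h|^2_{\sigma_{1,s}}\,d\mu_s\leq\int_{\cX_s}\tr_{\sigma_{1,s}}\sigma_{t,s}\,d\mu_s\leq n.
$$
Since $S$ is compact, the metrics $\sigma_{1,s}$ satisfy a uniform Poincaré inequality, and $D$ is bounded. The second statement follows from Proposition~\ref{pr:known}(a).
\end{proof}

Let $\nu$ be the smooth probability measure on $\cX$ that is composed of $\mu_{\omega_S}$ and the measures $\mu_s$. The normalization \eqref{eq:norm} carries the mean value inequality from the fibers to the total space.

\begin{lemma}\label{le:total}
Let $c>0$ be fixed such that all forms $\wt\omega_t=\omega_{\cX,t}+cf^*\omega_S$ are Kähler. There is a constant $C$, independent of $t$, such that all $\wt\omega_t$-psh functions $w$ satisfy
$$
\sup_\cX w\leq\int_\cX w\,d\nu+C.
$$
\end{lemma}
\begin{proof}
By regularization we may assume that $w$ is smooth. Set $\Omega=\wt\omega_t+\ddb w\geq0$ and
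$$
W(s)=\int_{\cX_s}w\,d\mu_s=\frac1{\vol_t}\,f_*(w\,\omega_{\cX,t}^n)(s).
$$
By Lemma~\ref{le:fib} and \eqref{eq:mean}, $w\leq W\circ f+C$. As $\omega_{\cX,t}$ is closed,
$$
\vol_t\cdot\ddb W=f_*(\Omega\wedge\omega_{\cX,t}^n)-f_*(\wt\omega_t\wedge\omega_{\cX,t}^n).
$$
By the normalization, $f_*(\wt\omega_t\wedge\omega_{\cX,t}^n)=c\vol_t\omega_S$. In the other term we expand $\omega_{\cX,t}^n=(\wt\omega_t-cf^*\omega_S)^n$. Summands with two or more factors $f^*\omega_S$ have fiber integral zero for degree reasons, so
$$
f_*(\Omega\wedge\omega_{\cX,t}^n)=f_*(\Omega\wedge\wt\omega_t^n)-nc\vol_t\omega_S\geq-nc\vol_t\omega_S.
$$
Hence $\ddb W\geq-(n+1)c\,\omega_S$, and \eqref{eq:hartogs} on $S$ implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
By Lemma~\ref{le:fib} and Proposition~\ref{pr:bcs} there is a number $c'$ such that $\omega_{\cX,t}+c'f^*\omega_S$ is Kähler for all $t$.

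The class $[\eta_t]$ contains a semi-positive form $\eta_t'$, obtained from \eqref{eq:norm} by using a Kähler form in $\lambda+t[\omega]$ in place of $\omega_t'$. Since $\int_\cX(\omega_{\cX,t}+c'f^*\omega_S)\wedge\omega^{N-1}>0$, the integrals $\int_S\eta_t'\wedge f_*(\omega^{N-1})$ are bounded. The form $f_*(\omega^{N-1})$ is strictly positive. Hence the classes $[\eta_t]$ are bounded, and so are their $\omega_S$-harmonic representatives $\zeta_t$, with all derivatives. This proves (a).

By Proposition~\ref{pr:bcs}, $2\pi c_1(\cX)=f^*[\beta]$ with $\beta=\Ric(\omega_S)-\omega^{WP}$. Choose a $\theta$-psh function $\psi$ and $m>0$ with $e^{-m\psi}\in L^1$. Then choose $c''>0$ with $mc''\omega_S+\beta\geq0$. The current
$$
m(\theta+\ddb\psi)+f^*(mc''\omega_S+\beta)
$$
is klt and lies in $m(\lambda+c''f^*[\omega_S])+2\pi c_1(\cX)$. By Theorem~\ref{th1} there is a $(\theta+c''f^*\omega_S)$-psh function $V\leq0$ with vanishing Lelong numbers.

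Now let $c\geq c'$ be so large that $c\,\omega_S-\zeta_t\geq c''\omega_S$ for all $t$. We write
$$
\wt\omega_t=\theta+t\omega+f^*(c\,\omega_S-\zeta_t)+\ddb\Phi_t,\qquad\int_\cX\Phi_t\,d\nu=0.
$$
The function $V-\Phi_t$ is $\wt\omega_t$-psh and has non-positive mean value. Lemma~\ref{le:total} gives
\begin{equation}\label{eq:final}
\Phi_t\geq V-C\qquad\text{for all }0<t\leq1.
\end{equation}
If $\wt\omega_{t_i}$ converges weakly, then along a subsequence $\zeta_{t_i}$ converges smoothly and $\Phi_{t_i}$ converges in $L^1$ to a potential $\Phi$ of the limit. By \eqref{eq:final}, $\Phi\geq V-C$. So the Lelong numbers of $\Phi$ vanish, which proves (b).
\end{proof}

The last estimate also gives a uniform bound before passing to the limit.

\begin{remark}
By \eqref{eq:final}, for every $k>0$
$$
\sup_{0<t\leq1}\int_\cX e^{-k\Phi_t}\,d\nu<\infty .
$$
If $S$ is a point, this is an a priori estimate for the Ricci flat potentials in the classes $\lambda+t[\omega]$, valid for every nef class $\lambda$ on every Calabi-Yau manifold.
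\end{remark}

\end{document}
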